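\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sep}{\mathrm{Sep}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}

\title{Near-Optimal Testing of Entanglement\\ from Single-Copy Measurements}
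\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of deciding whether an unknown state on $\C^d\otimes\C^d$ is separable or $\eps$-far in trace distance from all separable states, when its copies are measured one at a time. Full tomography does this with $d^6/\eps^2$ copies, and the known approach to lower bounds cannot go beyond $d^3/\eps^2$. We prove that the optimal number of copies is $\min(d^5/\eps^4,\,d^6/\eps^2)$, up to a polylogarithmic factor. The upper bound only requires non-adaptive local measurements. The lower bound holds for all adaptive protocols, including those which measure the two halves of a copy jointly. It combines a moment matching construction with a Gaussian integration by parts, which replaces the usual second moment computation. As a consequence, a quantum memory saves a polynomial factor in entanglement testing, and without one the test is nearly as costly as tomography when $\eps\leq d^{-1/2}$.
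\end{abstract}

\section{Introduction}

An experimenter who prepares a bipartite quantum state often has to check that it is entangled. Many criteria are available for this purpose~\cite{GT09}, but the practical ones only detect some entangled states. A procedure that detects every state with a given amount of entanglement can be built from full tomography, at a high cost. This cost is even higher in the usual experimental situation, where copies of the state cannot be stored and have to be measured one by one. In this work, we determine how much of it is necessary.

Let $\rho$ be an unknown state on $\C^d\otimes\C^d$, that is, a positive semidefinite matrix with unit trace. The set $\Sep$ of separable states is the convex hull of the pure product states $xx^*\otimes yy^*$. Given $\eps\in(0,1)$, we consider the testing problem
\begin{equation}\label{eq:problem}
H_0:\ \rho\in\Sep\qquad\text{against}\qquad H_1:\ \dist(\rho,\Sep):=\min_{\sigma\in\Sep}\tfrac12\|\rho-\sigma\|_1\geq\eps\ .
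\end{equation}
The number of copies needed for~\eqref{eq:problem} was raised as an open question by Montanaro and de Wolf~\cite{MdW16}, and was studied by B\u{a}descu and O'Donnell~\cite{BO19}. We address it for single-copy measurements, which we now define.

\subsection{Single-copy protocols}

A measurement is a finite family of positive semidefinite matrices that sum to the identity. When it is applied to $\rho$, the element $E$ is observed with probability $\tr(E\rho)$. A \emph{single-copy protocol} with $n$ copies proceeds in $n$ steps. At each step, it picks a measurement on $\C^d\otimes\C^d$, as a function of the earlier outcomes and of a random seed, and applies it to a fresh copy of $\rho$. It ends by accepting or rejecting. We write $f(\rho)$ for its acceptance probability.

The protocol solves~\eqref{eq:problem} if $f(\rho)\geq 2/3$ under $H_0$ and $f(\rho)\leq 1/3$ under $H_1$. We denote by $n^*(d,\eps)$ the smallest $n$ for which such a protocol exists. The model contains all entanglement witnesses and all randomized measurement schemes. It also allows unlimited adaptivity and computation.

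\subsection{Our Contribution}

Our main result is that, for all $d\geq2$ and all $\eps$ below a numerical constant,
\begin{equation}\label{eq:main}
\frac{c}{\log^{28}(d/\eps)}\,\min\Big(\frac{d^5}{\eps^4},\frac{d^6}{\eps^2}\Big)\ \leq\ n^*(d,\eps)\ \leq\ C\min\Big(\frac{d^5}{\eps^4},\frac{d^6}{\eps^2}\Big)\ .
\end{equation}
At fixed accuracy, the exponent of $d$ is therefore $5$. For $\eps\leq d^{-1/2}$, no protocol improves on tomography by more than a polylogarithmic factor.

The upper bound is the simpler part. The two parties measure their halves in independent random bases, and we estimate the squared Frobenius distance to $\Sep$ after removing the bias of its quadratic term.

Most of the paper is devoted to the lower bound. We borrow the main idea of the lower bound of Th\'epaut and Verzelen~\cite{TV21} for Schatten norms of a noisy matrix. Their two priors are sums of many random rank-one terms whose weights have matching moments. They compare the priors by exchanging one term at a time while revealing all the others. We use rank-one terms that are product states. Nonnegative weights then give a separable state, whereas a fraction of negative weights gives a state that is far from $\Sep$.

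In~\cite{TV21}, a single exchange is handled by an explicit $\chi^2$ computation. This is not available here, because the measurements depend on the data. We instead move the weights along a path on which their first power sums are constant. An exact integration by parts then bounds the effect of this move in terms of the operator norm of a matrix martingale. To control this martingale, we show that the protocol never aligns its measurements with the hidden vectors, because their conditional posterior distributions remain strongly log-concave on a set of high probability.

\subsection{Related Literature}

\paragraph{Separability testing.} For unrestricted measurements on $\rho^{\otimes n}$, a lower bound of order $d^2$ is proved in~\cite{MdW16}. It is extended in~\cite{BO19} to $d^2/\eps^2$ for $\eps\gtrsim d^{-1/2}$, and tomography gives the upper bound $d^4/\eps^2$~\cite{OW16,HHJWY17}. Both lower bounds are reductions from testing whether $\rho$ is maximally mixed. With single-copy measurements, the latter problem costs $d^3/\eps^2$ copies in dimension $d^2$~\cite{BCL20,CHLL22}, so such reductions cannot give more. Tomography costs $d^6/\eps^2$ copies~\cite{GKKT20,CHLLS23}. We are not aware of any earlier bound on $n^*(d,\eps)$ strictly between these two rates. Testing whether a \emph{pure} state is a product is a different and much easier problem; see~\cite{AB26} for the single-copy case. For the computational problem, where $\rho$ is given explicitly, see~\cite{Gur03,JWX26}.

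\paragraph{Limits of entanglement criteria.} Aubrun and Szarek~\cite{AS17} show that exponentially many positive maps are needed to detect all robustly entangled states. Liu et al.~\cite{LLCM22} show that criteria based on few observables rarely detect random states. These results count criteria or observables, rather than copies. The scale $d^{-1/2}$ in~\eqref{eq:main} also governs the separability of random states~\cite{ASY14}.

\paragraph{Moment matching.} Priors with matching moments are a classical tool for non-smooth functionals~\cite{LNS99,CL11,WY16}. For quantum states, they have recently led to strong lower bounds for spectrum and entropy estimation under collective measurements~\cite{FOW26,Wang26}; see also~\cite{PTTW25,BST26}. Those problems are invariant under all unitary conjugations, which is not the case for~\eqref{eq:problem}.

\paragraph{Lower bounds for adaptive measurements.} Matrix martingales are used in~\cite{CHLL22} for state certification. The idea of showing that the posterior distribution stays spread out is central in the tomography bound of~\cite{CHLLS23}. Keskin et al.~\cite{KLMR26} combine Fisher information with a log-Sobolev inequality. Closer to our setting, Liu~\cite{Liu26} compares two ensembles of states directly, in order to bound the cost of estimating moments of a fixed order. Our proofs do not rely on the results of these papers.

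\subsection{Notation}

The letters $c$ and $C$ stand for positive numerical constants whose value may change between occurrences. We write $\|\cdot\|_1$, $\|\cdot\|_2$ and $\|\cdot\|_\infty$ for the trace, Frobenius and operator norms, $|x|$ for the Euclidean norm of a vector, and $\preceq$ for the semidefinite order. Logarithms are natural, and $[M]=\{1,\ldots,M\}$.

Section~\ref{sec:upper} describes the tests and Section~\ref{sec:lower} the lower bound. Consequences and open questions are discussed in Section~\ref{sec:discussion}. All proofs are in Section~\ref{sec:proofs}, and the published inequalities that we need are stated in the appendix.

\section{Tests based on local measurements}\label{sec:upper}

\subsection{Plug-in test}

For each copy, the two parties measure their halves in independent Haar-distributed orthonormal bases. Let $u$ and $v$ be the basis vectors that they observe. As in~\cite{GKKT20,HKP20}, we form
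\[
Y=\big((d+1)uu^*-I\big)\otimes\big((d+1)vv^*-I\big)\ .
\]
This gives independent matrices $Y_1,\ldots,Y_n$, whose average is denoted by $\overline Y$.

\begin{lem}\label{lem:Y}
We have $\E[Y]=\rho$, $\|Y\|_\infty\leq d^2$ and $\|Y\|_2\leq 2d^2$. For any Hermitian matrix $B$, we have $\E[\tr(BY)^2]\leq C\|B\|_2^2$.
\end{lem}

The plug-in test accepts when $\min_{\sigma\in\Sep}\|\overline Y-\sigma\|_1<\eps$. Its analysis is standard.

\begin{prp}\label{prp:plugin}
The plug-in test solves~\eqref{eq:problem} as soon as $n\geq 12d^6/\eps^2$.
\end{prp}

\subsection{Debiased distance}

The squared Frobenius distance from $\rho$ to $\Sep$ can be written as
\[
\Delta(\rho)=\tr(\rho^2)-\max_{\sigma\in\Sep}\big[2\tr(\rho\sigma)-\tr(\sigma^2)\big]\ .
\]
The first term has an unbiased estimator. The second one only involves the values of $\rho$ on product vectors, which form a set of dimension of order $d$. This suggests the statistic
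\[
T=U-\max_{\sigma\in\Sep}\big[2\tr(\overline Y\sigma)-\tr(\sigma^2)\big]\ ,\qquad\text{where}\quad U=\frac{1}{n(n-1)}\sum_{t\neq t'}\tr(Y_tY_{t'})\ .
\]

\begin{thm}\label{thm:upper}
For any state $\rho$ and any $n\geq d^5$, we have $|T-\Delta(\rho)|\leq C\sqrt{d/n}$ with probability at least $0.8$. The test that accepts when $T\leq 2\eps^2/d^2$ solves~\eqref{eq:problem} as soon as $n\geq Cd^5/\eps^4$.
\end{thm}

Proposition~\ref{prp:plugin} and Theorem~\ref{thm:upper} together give the upper bound in~\eqref{eq:main}.

\section{Minimax lower bound}\label{sec:lower}

\begin{thm}\label{thm:lower}
There exist numerical constants $c,\eps_0>0$ such that, for all $d\geq 2$ and $\eps\in(0,\eps_0]$,
\[
n^*(d,\eps)\geq \frac{c}{\log^{28}(d/\eps)}\,\min\Big(\frac{d^5}{\eps^4},\frac{d^6}{\eps^2}\Big)\ .
\]
\end{thm}

The rest of this section describes the three ingredients of the proof. We set $q=\lfloor d/2\rfloor$ and assume that $q$ exceeds a large numerical constant. Small dimensions are dealt with in Section~\ref{sec:proof_lower}.

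\subsection{Weights with matching moments}

We need two lists of weights with the same first power sums, one nonnegative and the other not. We also need to join them by a path.

\begin{lem}\label{lem:weights}
There exist numerical constants $\kappa\in(0,1/4]$ and $C\geq1$ such that the following holds. For any integer $K\geq2$, set $N=K^4$ and $\Theta=CN$. There exist an integer $r\in[N,\Theta]$ and a continuously differentiable map $\theta:[0,1]\to\R^r$ such that
\begin{enumerate}
\item[(a)] for $k=1,\ldots,K$, the sum $\sum_i\theta_i(s)^k$ does not depend on $s$;
\item[(b)] $\theta_i(s)=-\kappa s$ for $i\leq N$, and $\theta_i(s)>0$ for $i>N$;
\item[(c)] $\max_i|\theta_i'(s)|\leq1$ and $\sum_i|\theta_i(s)|\leq\Theta$.
\end{enumerate}
\end{lem}

\noindent{\bf Remark}: At $s=1$, the negative weights carry a fraction of the total mass that does not decrease with $K$. This is what allows $\eps$ to be a constant. It is obtained by giving small multiplicities to large weights, in the spirit of the reweighted priors of~\cite{WY16}.

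\medskip
From now on, we fix $K=\lceil 6\log q\rceil$.

\subsection{Construction of the priors}

Each party uses a subspace $\C^2\otimes\C^q$ of $\C^d$. We order the four factors as $(\C^2\otimes\C^2)\otimes(\C^q\otimes\C^q)$. With $\phi=(e_0\otimes e_0+e_1\otimes e_1)/\sqrt2$, define
\[
\omega=\frac{I_4+2\phi\phi^*}{6}\ ,\qquad \rho_\star=\omega\otimes\frac{I}{q^2}\ ,\qquad \cT(X)=\frac{I_4}{4}\otimes X-\tr(X)\rho_\star\ ,
\]
where $X$ is a matrix on $\C^q\otimes\C^q$. The isotropic state $\omega$ is separable, since it is the average of $xx^*\otimes\bar x\bar x^*$ over the unit sphere of $\C^2$. The eigenvalues of $\rho_\star$ lie between $1/(6q^2)$ and $1/(2q^2)$. Yet $\rho_\star$ is on the boundary of $\Sep$, so that small perturbations can make it entangled. Note that $\tr\cT(X)=0$.

A \emph{block} consists of independent complex Gaussian vectors $a_1,\ldots,a_r$ and $b$ in $\C^q$, each with distribution $\mathcal{CN}(0,I/q)$. We write $\ba$ for the $q\times r$ matrix with columns $a_i$, and we set
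\[
A(s)=\sum_{i=1}^r\theta_i(s)a_ia_i^*\ ,\qquad \Pi=\sum_{i=1}^Na_ia_i^*\ ,\qquad B=bb^*\ .
\]
Take $M$ independent blocks, indexed by $j\in[M]$, and a scale $w>0$. For $l=0,\ldots,M$, define
\begin{equation}\label{eq:hybrid}
\rho^{(l)}=\rho_\star+w\,\cT\Big(\sum_{j\leq l}A_j(1)\otimes B_j+\sum_{j>l}A_j(0)\otimes B_j\Big)\ .
\end{equation}
The null prior is the law of $\rho^{(0)}$, and the alternative prior is the law of $\rho^{(M)}$. Let $\sigma^{(l)}$ be the matrix obtained by deleting the term $j=l$ from~\eqref{eq:hybrid}. We also set
\[
m=MN\ ,\qquad\gamma=m/q^2\ ,\qquad\Gamma=\min(\gamma,\sqrt\gamma\log q)\ .
\]
For $J\subset[M]$, let $\cE_J$ be the event that $\|\sum_{j\in J}\Pi_j\otimes B_j\|_\infty\leq C_0\gamma$ and that
\[
\|\ba_j\|_\infty\leq2\ ,\qquad \min_i|a_{ji}|^2\geq1/2\ ,\qquad 1/2\leq|b_j|^2\leq2\qquad\text{for all }j\in J\ .
\]
The event $\cE=\cE_{[M]}$ is contained in every $\cE_J$.

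\begin{prp}\label{prp:priors}
There exist numerical constants $C_0$, $c_1\leq1/144$ and $c_2$ such that the following holds whenever $1\leq\gamma\leq q/\log^6q$ and $wm\leq c_1$.
\begin{enumerate}
\item[(a)] $\P(\cE^c)\leq e^{-cq}$.
\item[(b)] On $\cE$, all the $\rho^{(l)}$ are states, and $\rho^{(0)}$ is separable. On $\cE_{[M]\setminus\{l\}}$, the matrix $\sigma^{(l)}$ is a state and $\sigma^{(l)}\succeq I/(24q^2)$.
\item[(c)] With probability at least $0.9$, the event $\cE$ holds and $\dist(\rho^{(M)},\Sep)\geq c_2wm/\Gamma$.
\end{enumerate}
\end{prp}

\subsection{Reduction to a single block}

The states $\rho^{(l-1)}$ and $\rho^{(l)}$ only differ through the weights of block $l$. The next result shows that no protocol notices this change, even if it knows all the other blocks. Define the cutoff $\chi(\ba)=\min\{1,(3-\|\ba\|_\infty)_+\}$ and the set $\cD=\{(\ba,b):\|\ba\|_\infty\leq3,\ |b|\leq2\}$.

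\begin{prp}\label{prp:block}
Let $\sigma\succeq I/(24q^2)$ be a state on $(\C^2\otimes\C^2)\otimes(\C^q\otimes\C^q)$, and let $0<w\leq1/(144q^2)$. Then $\sigma+w\cT(A(s)\otimes B)$ is a state for all $(\ba,b)\in\cD$ and $s\in[0,1]$. Consider any single-copy protocol with
\begin{equation}\label{eq:n}
n\leq\frac{q}{w^2\log^{20}(1/w)}
\end{equation}
copies, and set $\Psi(s)=\E\big[\chi(\ba)\1_{|b|\leq2}\,f\big(\sigma+w\cT(A(s)\otimes B)\big)\big]$. Then $|\Psi(1)-\Psi(0)|\leq q^{-4}$.
\end{prp}

\noindent{\bf Remark}: The two regimes of Theorem~\ref{thm:lower} can be read from these statements, ignoring logarithms. Proposition~\ref{prp:priors} gives $\eps\approx wq^2\sqrt\gamma$, so that~\eqref{eq:n} becomes $n\lesssim q^5\gamma/\eps^2$. Positivity of the states requires $\gamma\lesssim\eps^{-2}$. The negative weights are only guaranteed to create entanglement for $\gamma\lesssim q$.

\section{Discussion}\label{sec:discussion}

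\subsection{Quantum memory and entanglement measures}

With collective measurements, tomography solves~\eqref{eq:problem} from $Cd^4/\eps^2$ copies~\cite{OW16}. By Theorem~\ref{thm:lower}, the absence of a quantum memory thus costs at least a factor $\min(d/\eps^2,d^2)$, up to logarithms. In contrast, \eqref{eq:main} shows that adaptivity and joint measurements of the two halves of a copy save at most a polylogarithmic factor.

The lower bound also applies to the estimation of entanglement measures.

\begin{cor}\label{cor:measures}
Let $\delta\leq\eps_0^2/2$. Consider a single-copy protocol that, for every state, estimates the relative entropy of entanglement within $\delta$ with probability at least $2/3$. It uses at least $c\min(d^5/\delta^2,d^6/\delta)/\log^{28}(d/\delta)$ copies. The same holds for the entanglement of formation.
\end{cor}

\subsection{Logarithmic factors and computation}

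We have not optimized the exponent $28$. We do not know whether a logarithmic saving over Theorem~\ref{thm:upper} is possible, as it is for many non-smooth functionals. Besides, both of our tests optimize over $\Sep$, and we make no claim about their running time.

\subsection{Other settings}

Our lower bound needs the vectors of both parties to remain hidden. When the two local dimensions are very different, the smaller vector is easier to find, and adaptivity may then be useful. It would also be interesting to treat protocols that measure a bounded number of copies at a time, as has been done for tomography~\cite{KLMR26}.

\section{Proofs}\label{sec:proofs}

\subsection{Local measurements}

\begin{proof}[Proof of Lemma~\ref{lem:Y}]
The matrix $(d+1)uu^*-I$ has one eigenvalue equal to $d$, and the others equal $-1$. This gives the two norm bounds.

Write $\E_0$ for the expectation when $u$ and $v$ are independent and uniform on the unit sphere. The actual law of $(u,v)$ has density $h_0=d^2(u\otimes v)^*\rho(u\otimes v)$ with respect to this one. Since $\E_0[uu^*\otimes uu^*]=(I+\mathrm{swap})/(d(d+1))$, every Hermitian $d\times d$ matrix $B$ satisfies
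\begin{align*}
\E_0\big[d\,u^*Bu\,\big((d+1)uu^*-I\big)\big]&=B\ ,\\
\E_0\big[\tr\big(B((d+1)uu^*-I)\big)^2\big]&=(1+1/d)\|B\|_2^2-(\tr B)^2/d\leq2\|B\|_2^2\ .
\end{align*}
By tensorization, $\E[Y]=\rho$, and $h=\tr(BY)$ satisfies $\E_0[h^2]\leq4\|B\|_2^2$ for every Hermitian $d^2\times d^2$ matrix $B$.

Both $h_0$ and $h$ are restrictions to the spheres of real polynomials that are homogeneous of degree two in $u$ and of degree two in $v$. For such polynomials, $\|\cdot\|_{L^4}\leq9\|\cdot\|_{L^2}$ under $\E_0$. Indeed, this holds for Gaussian vectors by Lemma~\ref{lem:standard}(a), and the radii factor out by independence. By H\"older's inequality, it follows that $\|h_0\|_{L^2}\leq81\|h_0\|_{L^1}=81$. Hence, $\E[h^2]=\E_0[h_0h^2]\leq\|h_0\|_{L^2}\|h\|_{L^4}^2\leq C\|B\|_2^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prp:plugin}]
We have $\E\|\overline Y-\rho\|_1^2\leq d^2\,\E\|\overline Y-\rho\|_2^2\leq4d^6/n$. Thus, $\|\overline Y-\rho\|_1<\eps$ with probability at least $2/3$. On this event, the test is correct by the triangle inequality.
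\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $S$ be the supremum of $\mathrm{Re}\,(x\otimes y)^*(\overline Y-\rho)(x'\otimes y')$ over unit vectors $x,y,x',y'$. Separable states are mixtures of pure product states, so that
\[
|T-\Delta(\rho)|\leq|U-\tr(\rho^2)|+2S\ .
\]
The statistic $U$ is unbiased. The variance formula for $U$-statistics and Lemma~\ref{lem:Y} give
\[
\Var(U)\leq\frac{4\,\E[\tr(\rho Y)^2]}{n}+\frac{2\,\E[\tr(Y_1Y_2)^2]}{n(n-1)}\leq\frac Cn+\frac{Cd^4}{n^2}\leq\frac Cn\ .
\]
The expression defining $S$ is real-linear in each of the four vectors. Hence, $S$ is at most twice the maximum over a product of four $1/8$-nets, which has at most $17^{8d}$ points. At each point, we have an average of $n$ independent centered variables, bounded by $2d^2$ and with variance at most $C$. By Bernstein's inequality and a union bound, $S\leq C(\sqrt{d/n}+d^3/n)\leq C\sqrt{d/n}$ with probability at least $0.9$. Together with Chebyshev's inequality for $U$, this proves the first claim.

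For the second claim, note that $\Delta(\rho)=0$ under $H_0$. Under $H_1$, we have $\Delta(\rho)\geq4\eps^2/d^2$, because $\|\cdot\|_1\leq d\|\cdot\|_2$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:weights}}

Consider the set $\cY=\{0,1,2,3\}\cup\{i^2:2\leq i\leq K\}$, which has $K+3$ elements. Give to $y\in\cY$ the multiplicity $n_y=\lceil K^4/(1+y)^2\rceil$. Then $n_0=N$, $n_0/n_y\leq(1+y)^2$, and
\begin{equation}\label{eq:mass}
\sum_{y\in\cY}n_y(1+y)\leq K^4\sum_{y\in\cY}\frac1{1+y}+\sum_{y\in\cY}(1+y)\leq CN\ .
\end{equation}
For $z=(z_y)_{y\in\cY}$ in the box $\{\max_y|z_y-y|\leq1/4\}$, set $\lambda_y(z)=\prod_{y'\neq y}(z_y-z_{y'})^{-1}$. These are the coefficients of a divided difference of order $K+2$. Therefore,
\begin{equation}\label{eq:divided}
\sum_{y\in\cY}\lambda_y(z)z_y^{k-1}=0\qquad\text{for }k=1,\ldots,K\ .
\end{equation}

We claim that $|\lambda_y(z)/\lambda_0(z)|\leq C(1+y)^{-2}$ on the box. First consider its center. For $y=i^2$ with $i\geq1$, the product of $|i^2-j^2|$ over $j\in\{0,\ldots,K\}\setminus\{i\}$ equals $(K-i)!(K+i)!/2$. Hence,
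\[
\Big|\frac{\lambda_y}{\lambda_0}\Big|=\frac{2(K!)^2}{(K-i)!(K+i)!}\cdot\frac{6}{|y-2||y-3|}\leq\frac{12}{|y-2||y-3|}\ .
\]
For $y\in\{2,3\}$, the ratio is at most $3\prod_{j\geq2}j^2/(j^2-3)<\infty$. At any other point of the box, each factor $|z_y-z_{y'}|$ differs from $|y-y'|$ by a relative error of at most $1/(2|y-y'|)\leq1/2$. Since $\sum_{y'\neq y}|y-y'|^{-1}\leq C$ uniformly in $y$ and $K$, each $|\lambda_y|$ changes by a bounded factor. The claim follows.

The smooth vector field $V_y(z)=-n_0\lambda_y(z)/(n_y\lambda_0(z))$ thus satisfies $|V_y|\leq C_1$ on the box, for a numerical constant $C_1\geq1$. Set $\kappa=1/(8C_1)$. The solution of $z'=\kappa V(z)$ with $z_y(0)=y$ stays in the box for $s\in[0,1]$, and it satisfies $z_0(s)=-\kappa s$. By~\eqref{eq:divided}, we have $\sum_yn_yz_y^{k-1}z_y'=0$ for $k\leq K$.

Let $\theta(s)$ list each $z_y(s)$ exactly $n_y$ times, starting with $y=0$. Then (a) and (b) hold. Property (c) and the bound on $r$ follow from~\eqref{eq:mass}.\qed

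\subsection{Proof of Proposition~\ref{prp:priors}}

Recall that $q$ is large, that $r,N,\Theta\leq C\log^4q$, and that $q\leq M\leq q^3$.

\medskip\noindent{\bf Proof of (a).} By Lemma~\ref{lem:standard}(b), the conditions on the individual blocks and the inequality $\|\sum_jB_j\|_\infty\leq CM/q$ all hold outside an event of probability $e^{-cq}$. Condition on vectors $b_j$ that satisfy these bounds.

Let $Z$ be the $q^2\times m$ matrix with columns $a_{ji}\otimes b_j$, for $j\leq M$ and $i\leq N$. It is a centered Gaussian matrix, and $ZZ^*=\sum_j\Pi_j\otimes B_j$. We have
\[
\|\E ZZ^*\|_\infty=\frac Nq\Big\|\sum_jB_j\Big\|_\infty\leq C\gamma\ ,\qquad\|\E Z^*Z\|_\infty\leq2\ .
\]
The covariance matrix of its entries has operator norm at most $2/q$. By Lemma~\ref{lem:free}, $\|Z\|_\infty^2\leq C_0\gamma$ outside an event of probability $e^{-cq}$.

\medskip\noindent{\bf Proof of (b).} Let $X=\sum_{j\in J}A_j(s_j)\otimes B_j$ with $s_j\in\{0,1\}$. On $\cE_J$, we have
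\begin{equation}\label{eq:trX}
|\tr X|\leq8\Theta M\leq Cm\qquad\text{and}\qquad X\succeq-\kappa\sum_{j\in J}\Pi_j\otimes B_j\succeq-C_0\gamma I\ .
\end{equation}
If $c_1$ is small enough, it follows that $w|\tr X|\leq1/2$ and
\[
\rho_\star+w\cT(X)=(1-w\tr X)\rho_\star+\frac w4I_4\otimes X\succeq\Big(\frac1{12}-\frac{C_0wm}4\Big)\frac I{q^2}\succeq\frac{I}{24q^2}\ .
\]
This matrix has unit trace. If all $s_j$ vanish, then all the weights are nonnegative, and the above expression is a convex combination of separable states.

\medskip\noindent{\bf Proof of (c).} For a small numerical constant $\delta\in(0,1)$, to be fixed below, we consider the witness
\[
W=W_0\otimes(G+\delta I)\ ,\qquad W_0=\frac{I_4}2-\phi\phi^*\ ,\qquad G=\sum_{j=1}^M\Big(\Pi_j\otimes B_j-\frac N{q^2}I\Big)\ .
\]
We extend it by zero to $\C^d\otimes\C^d$. Note that $\|W_0\|_\infty=1/2$, $\tr(W_0\omega)=0$ and $\tr W_0=1$. Each of the next three steps holds with probability at least $0.98$.

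\medskip\noindent\emph{Step 1: $\|W\|_\infty\leq C\Gamma$.} On $\cE$, we have $\|G\|_\infty\leq C\gamma$. For the other bound, multiply $\Pi_j\otimes B_j$ by the indicator of $\{\|\ba_j\|_\infty\leq2,\ |b_j|^2\leq2\}$. This changes nothing on $\cE$, and it changes the mean $NI/q^2$ by at most $e^{-cq}$ in operator norm. The truncated matrices lie between $0$ and $8I$, so that their squares have mean $\preceq8NI/q^2$. Lemma~\ref{lem:freedman} gives $\|G\|_\infty\leq C(\sqrt{\gamma\log q}+\log q)\leq C\sqrt\gamma\log q$.

\medskip\noindent\emph{Step 2: $\tr(W\sigma)\geq0$ for all $\sigma\in\Sep$.} We first show that
\begin{equation}\label{eq:rank2}
z^*Gz\geq-\delta|z|^2\qquad\text{for all $z$ of the form }x_1\otimes y_1+x_2\otimes y_2\ .
\end{equation}
By the singular value decomposition, it is enough to consider $|z|=1$ with the four vectors in the unit ball. Replace each of them by its nearest point in a $q^{-2}$-net of the ball. On $\cE$, we have $\|G\|_\infty\leq Cq$, so that $z^*Gz$ changes by at most $C/q\leq\delta/2$.

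For a fixed point $z$ of the net, the variables $z^*(\Pi_j\otimes B_j)z$ are independent and nonnegative, with mean $N|z|^2/q^2$. Their $L^2$ norms are at most $CN/q^2$, because $|(a\otimes b)^*z|^2\leq2\sum_{k=1}^2|a^*x_k|^2|b^*y_k|^2$. By Lemma~\ref{lem:standard}(c),
\[
\P\big(z^*Gz\leq-\delta/2\big)\leq\exp\Big(-\frac{c\delta^2q^4}{MN^2}\Big)=\exp\Big(-\frac{c\delta^2q^2}{\gamma N}\Big)\leq\exp\big(-c\delta^2q\log^2q\big)\ .
\]
The net has at most $(3q^2)^{8q}$ points, and~\eqref{eq:rank2} follows from a union bound.

Let $G'$ be the partial transpose of $G$ on the first party. It has the same law as $G$, so that it also satisfies~\eqref{eq:rank2} with high probability. The partial transpose of $W_0$ is $\psi\psi^*$, where $\psi=(e_0\otimes e_1-e_1\otimes e_0)/\sqrt2$. Take $x=e_0\otimes x_0+e_1\otimes x_1$ and $y=e_0\otimes y_0+e_1\otimes y_1$ in $\C^2\otimes\C^q$. Then
\[
(x\otimes y)^*W(x\otimes y)=z^*(G'+\delta I)z\geq0\ ,\qquad\text{where}\quad z=\frac{\bar x_0\otimes y_1-\bar x_1\otimes y_0}{\sqrt2}\ .
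\]
Product vectors of $\C^d\otimes\C^d$ project to product vectors of our subspace. This proves the claim.

\medskip\noindent\emph{Step 3: $\tr(W\rho^{(M)})\leq-cwm$.} Write $A_j=A_j(1)$ and $X=\sum_jA_j\otimes B_j$. Since $\tr(W\rho_\star)=0$,
\[
\tr(W\rho^{(M)})=\frac w4\Big(\delta\tr X+\sum_{j,k}T_{jk}\Big)\ ,\qquad T_{jk}=\tr\Big[\Big(\Pi_j\otimes B_j-\frac N{q^2}I\Big)(A_k\otimes B_k)\Big]\ .
\]
For the diagonal terms, we write $T_{jj}=-\kappa|b_j|^4\sum_{i\leq N}|a_{ji}|^4+R_j$. On $\cE$, the first term is at most $-\kappa N/16$. Since $\E|a_{ji}^*a_{ji'}|^2=1/q$ for $i\neq i'$, we have $\E|R_j|\leq CN\Theta/q$.

Given block $k$, the variables $T_{jk}$ with $j\neq k$ are independent and centered. Expanding $\Pi_j$ and $A_k$ shows that $\|T_{jk}\|_{L^2}\leq CN\Theta/q^2$. Therefore,
\[
\E\Big|\sum_jR_j+\sum_{j\neq k}T_{jk}\Big|\leq C\frac{MN\Theta}q+C\frac{M^{3/2}N\Theta}{q^2}\leq\frac{Cm\Theta}{\sqrt q}\ .
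\]
By Markov's inequality, this sum is at most $\kappa m/64$ with probability at least $0.99$. In view of~\eqref{eq:trX}, we can fix $\delta$ so that $\delta\tr X\leq\kappa m/64$ on $\cE$. We obtain $\tr(W\rho^{(M)})\leq-\kappa wm/128$.

\medskip
When the three steps and $\cE$ hold, every $\sigma\in\Sep$ satisfies
\[
C\Gamma\|\sigma-\rho^{(M)}\|_1\geq\tr\big[W(\sigma-\rho^{(M)})\big]\geq\kappa wm/128\ .
\]
This proves (c).\qed

\subsection{Proof of Proposition~\ref{prp:block}}

Set $L=\log(1/w)\geq2\log q$. We have $K\leq CL$ and $r,\Theta\leq CL^4$. Condition~\eqref{eq:n} gives $nw^2\leq qL^{-20}$ and $n\leq e^{3L}$. For any fixed $k$, the quantity $wqL^k$ tends to zero as $q\to\infty$, uniformly in $w$.

On $\cD$, we have $A(s)\otimes B\succeq-36\kappa I$ and $|\tr(A(s)\otimes B)|\leq36\Theta$. Hence, $w\cT(A(s)\otimes B)\succeq-3wI\succeq-\sigma/2$. The matrix $\rho=\sigma+w\cT(A(s)\otimes B)$ is therefore a state, and $\rho\succeq\sigma/2$.

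By conditioning on the seed, we may assume that the protocol is deterministic. We compress its measurements to our subspace and discard their zero elements. We fix $s\in[0,1]$ and write $A=A(s)$ and $\theta_i=\theta_i(s)$. Our goal is to bound $\Psi'(s)$.

\medskip\noindent{\bf Step 1: the likelihood.} Let $\tr_0$ be the partial trace over $\C^2\otimes\C^2$. For an element $E$ of a measurement, set $p_E=\tr(E\sigma)\geq\tr(E)/(24q^2)$ and
\[
F_E=\frac w{p_E}\Big(\frac{\tr_0E}4-\tr(E\rho_\star)I\Big)\ ,\qquad H_E=\frac w{p_E}\Big(\frac{\tr_0E}4+\tr(E\rho_\star)I\Big)\ .
\]
These matrices act on $\C^q\otimes\C^q$. With sums running over the elements of one measurement, they satisfy
\begin{equation}\label{eq:FH}
-H_E\preceq F_E\preceq H_E\ ,\qquad\tr H_E\leq18wq^2\ ,\qquad\sum_Ep_EF_E=0\ ,\qquad\sum_Ep_EH_E=2wI\ .
\end{equation}
The outcome $E$ has probability $\tr(E\rho)=p_E(1+\eta_E)$, where $\eta_E=\tr[F_E(A\otimes B)]$. On $\cD$,
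\begin{equation}\label{eq:eta}
1+\eta_E\geq1/2\qquad\text{and}\qquad|\eta_E|\leq C\Theta wq^2\leq C\Theta\ .
\end{equation}
For a matrix $H$ on $\C^q\otimes\C^q$, we define the $q\times q$ compressions
\[
H^b=(I\otimes b)^*H(I\otimes b)\ ,\qquad H^{a_i}=(a_i\otimes I)^*H(a_i\otimes I)\ .
\]
In particular, $\eta_E=\tr(F_E^bA)$. A subscript $t$ refers to the outcome observed at step $t$. Define
\[
X_t=\frac{F_t^b}{1+\eta_t}\ ,\qquad S(J)=\sum_{t\in J}X_t\quad\text{for }J\subset[n]\ .
\]
By~\eqref{eq:FH}, the $X_t$ are martingale differences given $(\ba,b)\in\cD$, and $\|X_t\|_\infty\leq Cwq^2$. Since $nw^2q^4\leq q^5$, integrating the tail bound of Lemma~\ref{lem:freedman} gives the crude estimate
\begin{equation}\label{eq:crude}
\E\big[\|S(J)\|_\infty^k\,\big|\,\ba,b\big]\leq q^{3k}\qquad\text{for }k\leq2K+2\ .
\end{equation}
The following much better bound is the only place where adaptivity is a difficulty. It is proved in Section~\ref{sec:score}.

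\begin{lem}\label{lem:score}
Draw $(\ba,b)$ from its Gaussian distribution conditioned on $\cD$, and run the protocol on $\rho$. For any deterministic $J\subset[n]$,
\[
\P\Big(\|S(J)\|_\infty>\frac q{3\Theta(K+1)}\Big)\leq e^{-cL^3}\ .
\]
\end{lem}

\noindent{\bf Step 2: derivatives of the acceptance probability.} For fixed $b$, we have $f(\rho)=g(A)$, where
\[
g(A)=\sum_{\text{accepting transcripts}}\ \prod_{t=1}^np_t\big(1+\tr(F_t^bA)\big)\ .
\]
This is a polynomial in the entries of $A$, which we treat as independent complex variables. Let $\partial$ be the $q\times q$ matrix of commuting operators $\partial_{\mu\nu}=\partial/\partial A_{\nu\mu}$, and let $\partial^k$ be its $k$-th matrix power. Each factor of the product is affine in $A$, with $\partial\tr(F_t^bA)=F_t^b$. Hence, on $\cD$,
\[
\partial^kg(A)=\E\Big[\1_{\text{accept}}\sum_{t_1,\ldots,t_k\text{ distinct}}X_{t_1}\cdots X_{t_k}\,\Big|\,\ba,b\Big]\ .
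\]
We now use the standard decoupling by a random partition~\cite{dlPG99}. Assign each $t\in[n]$ independently and uniformly to one of $k$ classes $J_1,\ldots,J_k$. A given tuple of distinct indices belongs to $J_1\times\cdots\times J_k$ with probability $k^{-k}$. The sum over distinct indices is thus $k^k$ times the average of $S(J_1)\cdots S(J_k)$ over the partition.

Together with~\eqref{eq:crude} and H\"older's inequality, this yields
\begin{equation}\label{eq:crude2}
\|\partial^kg\|_\infty\leq(kq^3)^k\qquad\text{on $\cD$, for }k\leq K+1\ .
\end{equation}
For $k=K+1$, we distinguish whether all the $\|S(J_l)\|_\infty$ obey the bound of Lemma~\ref{lem:score}. On the complement of this event, we use the Cauchy--Schwarz inequality and~\eqref{eq:crude}. Since $K\log q\leq CL^2$, we get
\begin{equation}\label{eq:top}
\E\big[\1_{\cD}\|\partial^{K+1}g\|_\infty\big]\leq\Big(\frac q{3\Theta}\Big)^{K+1}+(kq^3)^k\big(ke^{-cL^3}\big)^{1/2}\leq2\Big(\frac q{3\Theta}\Big)^{K+1}\ .
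\end{equation}

\noindent{\bf Step 3: integration by parts.} Write $\chi$ for $\chi(\ba)\1_{|b|\leq2}$, and define
\[
\alpha_{i,k}=\E\big[\chi\,a_i^*(\partial^kg)a_i\big]\ ,\qquad\beta_k=\E\big[\chi\tr(\partial^kg)\big]\ .
\]
By the chain rule, $\Psi'(s)=\sum_i\theta_i'\alpha_{i,1}$.

For a Lipschitz function $\Phi$ with compact support, the Gaussian vector $a_i$ satisfies $\E[\bar a_{i\mu}\Phi]=q^{-1}\E[\partial\Phi/\partial a_{i\mu}]$, where we use Wirtinger derivatives. For a polynomial $h$, we have $\partial h(A)/\partial a_{i\mu}=\theta_i\sum_\nu\bar a_{i\nu}\partial_{\nu\mu}h(A)$. Apply these two identities to $\Phi=\chi\cdot((\partial^kg)a_i)_\mu$ and sum over $\mu$. The derivative falls on $a_i$, on $\partial^kg$ or on $\chi$. This gives
\begin{equation}\label{eq:stein}
\alpha_{i,k}=\frac{\beta_k}q+\frac{\theta_i}q\alpha_{i,k+1}+\frac{\zeta_{i,k}}q\ ,\qquad\zeta_{i,k}=\E\Big[\sum_\mu\frac{\partial\chi}{\partial a_{i\mu}}\big((\partial^kg)a_i\big)_\mu\Big]\ .
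\end{equation}
The function $\chi$ is $1$-Lipschitz in $\ba$. Its gradient vanishes outside $\cD\cap\{\|\ba\|_\infty\geq2\}$, an event of probability at most $e^{-cq}$. By~\eqref{eq:crude2}, it follows that $|\zeta_{i,k}|\leq Ce^{-cq}(kq^3)^k$.

Iterating~\eqref{eq:stein}, we arrive at
\[
\Psi'(s)=\sum_{k=1}^K\frac{\beta_k}{q^k}\sum_i\theta_i'\theta_i^{k-1}+\sum_i\theta_i'\Big(\frac{\theta_i}q\Big)^K\alpha_{i,K+1}+\sum_{k=1}^K\sum_i\frac{\theta_i'\theta_i^{k-1}}{q^k}\zeta_{i,k}\ .
\]
The first term vanishes by Lemma~\ref{lem:weights}(a). Here it is essential that all the terms of a block share the same vector $b$, so that $\beta_k$ does not depend on $i$. By~\eqref{eq:top}, the second term is at most $Crq3^{-K}\leq q^{-5}$ in absolute value. The third term is at most $e^{-cq}$, because $K\leq C\log q$. Thus, $|\Psi'(s)|\leq q^{-4}$ for all $s\in[0,1]$.\qed

\subsection{Proof of Lemma~\ref{lem:score}}\label{sec:score}

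Set $\Lambda=L^3$ and $\bar\eta=\Theta\Lambda^2w\leq1/2$. Throughout the proof, $x$ ranges over the $r+1$ hidden vectors $b,a_1,\ldots,a_r$. We say that an element $E$ is \emph{regular} if
\begin{equation}\label{eq:regular}
\tr H_E^x\leq\Lambda wq\ \text{ for all }x\ ,\qquad\text{and}\qquad(a_i\otimes b)^*H_E(a_i\otimes b)\leq\Lambda^2w\ \text{ for all }i\ .
\end{equation}
A regular element satisfies $|\eta_E|\leq\bar\eta$. We introduce the following objects.
\begin{itemize}
\item $\cR_t$ is the event that the first $t$ outcomes are regular.
\item $\cB_t=\bigcap_x\cB_t^x$, where $\cB_t^x$ is the event
\[
\Big\|\sum_{l\leq t}F_l^x\Big\|_\infty+2\bar\eta\,\Big\|\sum_{l\leq t}H_l^x\Big\|_\infty\leq\frac q{2\Theta}\ .
\]
It only depends on $x$ and on the first $t$ outcomes.
\item $\pi_{t+1}=\sum_Ep_E\1\{E\text{ is not regular}\}$, where $E$ ranges over the measurement used at step $t+1$. It is a function of $(\ba,b)$ and of the first $t$ outcomes.
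\end{itemize}

\noindent{\bf Step 1: the posterior distributions stay spread out.} We claim that, for all $t<n$,
\begin{equation}\label{eq:spread}
\E\big[\pi_{t+1}\1_{\cR_t\cap\cB_t}\big]\leq Cre^{-c\Lambda}\ .
\end{equation}
Condition on the first $t$ outcomes and on all the hidden vectors except one, which we call $x$. The conditions $(\ba,b)\in\cD$ and $\cR_t$ then restrict $x$ to a symmetric convex set. Indeed, $\|\ba\|_\infty$ is convex and even in each column, and each condition in~\eqref{eq:regular} either bounds a positive semidefinite quadratic form in $x$ or does not involve $x$. On this set, the conditional density of $x$ is proportional to
\[
\exp\big(-q|x|^2+\ell(x)\big)\ ,\qquad\ell(x)=\sum_{l\leq t}\log(1+\eta_l)\ ,
\]
and $\ell$ is an even function. The second derivative of $\log(1+\eta_l)$ along a real line is at most $\eta_l''/(1+\eta_l)$. Moreover, $|(1+\eta_l)^{-1}-1|\leq2\bar\eta$ on our set.

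If $x=a_i$, the second derivative of $\eta_l$ in the direction $h$ is $\eta_l''=2\theta_ih^*F_l^bh$. Since $|h^*F_l^bh|\leq h^*H_l^bh$, we get
\[
\ell''\leq2|\theta_i|\Big(\Big\|\sum_{l\leq t}F_l^b\Big\|_\infty+2\bar\eta\,\Big\|\sum_{l\leq t}H_l^b\Big\|_\infty\Big)|h|^2\leq q|h|^2\qquad\text{on }\cB_t^b\ .
\]
If $x=b$, then $\eta_l''=2\sum_i\theta_ih^*F_l^{a_i}h$. Since $\sum_i|\theta_i|\leq\Theta$, the same bound holds on $\bigcap_i\cB_t^{a_i}$.

In both cases, the event that we used is determined by the conditioning and contains $\cB_t$. On this event, the conditional law of $x$ given $\cR_t$ meets the assumptions of Lemma~\ref{lem:BL}. Consequently, for any matrix $Q\succeq0$ that is determined by the conditioning, and any $y>0$,
\begin{equation}\label{eq:quad}
\P\big(\cR_t\cap\cB_t\cap\{x^*Qx>y\tr(Q)/q\}\,\big|\,\text{first $t$ outcomes}\big)\leq Ce^{-cy}\ .
\end{equation}

Now fix an element $E$ of the measurement used at step $t+1$. This measurement is determined by the first $t$ outcomes. We have $\tr H_E^x=x^*Qx$, where $Q$ is a partial trace of $H_E$, and $\tr Q\leq18wq^2$. By~\eqref{eq:quad}, each condition of the first kind in~\eqref{eq:regular} fails on $\cR_t\cap\cB_t$ with conditional probability at most $Ce^{-c\Lambda}$.

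For the conditions of the second kind, apply~\eqref{eq:quad} with $x=a_i$, $y=\Lambda$ and $Q=H_E^b\,\1\{\tr H_E^b\leq\Lambda wq\}$. Summing over the $2r+1$ conditions, and then over $E$ with the weights $p_E$, proves~\eqref{eq:spread}.

\medskip\noindent{\bf Step 2: the stopped sums are small.} Let $\tau$ be the first $t\in\{0,\ldots,n-1\}$ at which the event $\cR_t\cap\cB_t\cap\{\pi_{t+1}\leq q^{-4}\}$ fails, and set $\tau=n$ if there is none. The event $\{t\leq\tau\}$ is determined by $(\ba,b)$ and the first $t-1$ outcomes. On this event, we have $\pi_t\leq q^{-4}$.

Fix $x$. By~\eqref{eq:FH}, we can write $F_E^x=(H_E^x)^{1/2}V(H_E^x)^{1/2}$ with $V$ Hermitian and $\|V\|_\infty\leq1$. It follows that $(F_E^x)^2\preceq\tr(H_E^x)H_E^x$. We also have $\tr H_E^x\leq Cwq^2$ and $\sum_Ep_EH_E^x\preceq CwI$. We separate the regular elements from the others and use~\eqref{eq:eta}. At any step $t\leq\tau$, this gives
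\begin{align}
\Big\|\sum_Ep_E(F_E^x)^2\Big\|_\infty&\leq C\Lambda w^2q+C(wq^2)^2\pi_t\leq C\Lambda w^2q\ ,\label{eq:var}\\
\Big\|\sum_Ep_E\eta_EF_E^x\Big\|_\infty&\leq C\bar\eta w+C\Theta(wq^2)^2\pi_t\leq C\Theta\Lambda^2w^2\ .\label{eq:drift}
\end{align}
The actual outcome probabilities are $p_E(1+\eta_E)\leq C\Theta p_E$. Therefore, at any step $t\leq\tau$, and conditionally on $(\ba,b)$ and the past, the following bounds hold in operator norm.
\begin{itemize}
\item The mean of $F_t^x$ is bounded by~\eqref{eq:drift}, and its second moment is at most $C\Theta\Lambda w^2q$.
\item The mean of $H_t^x$ is at most $C\Theta w$, and its second moment is at most $C\Theta w^2q^2$.
\item $X_t$ is centered, and its second moment is at most $C\Lambda w^2q$, by~\eqref{eq:eta} and~\eqref{eq:var}.
\end{itemize}
All these matrices have operator norm at most $Cwq^2$. We apply Lemma~\ref{lem:freedman} to the centered sums stopped at $\tau$. Outside an event of probability $Crqe^{-\Lambda}$, we get for all $x$ that
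\begin{align*}
\Big\|\sum_{t\leq\tau}F_t^x\Big\|_\infty&\leq C\big(\Lambda\sqrt{\Theta nw^2q}+\Lambda wq^2+\Theta\Lambda^2nw^2\big)\ ,\\
\Big\|\sum_{t\leq\tau}H_t^x\Big\|_\infty&\leq C\big(\Theta nw+\Lambda wq^2\big)\ ,\\
\Big\|\sum_{t\in J,\ t\leq\tau}X_t\Big\|_\infty&\leq C\big(\Lambda\sqrt{nw^2q}+\Lambda wq^2\big)\ .
\end{align*}
Recall that $nw^2\leq qL^{-20}$ and $\Theta\leq CL^4$. The quantity in the definition of $\cB_\tau^x$ is then at most $Cq(L^{-5}+L^{13}wq)\leq q/(2\Theta)$, so that $\cB_\tau$ holds. The last sum is at most $Cq(L^{-7}+L^3wq)\leq q/(3\Theta(K+1))$.

\medskip\noindent{\bf Step 3: the process is not stopped.} Suppose that $\tau=t<n$ and that $\cB_\tau$ holds. There are two possibilities.
\begin{itemize}
\item The event $\cR_t\cap\cB_t$ holds and $\pi_{t+1}>q^{-4}$. By~\eqref{eq:spread} and Markov's inequality, this has probability at most $Crq^4e^{-c\Lambda}$.
\item We have $t\geq1$, the event $\cR_{t-1}\cap\cB_{t-1}$ holds, and the outcome at step $t$ is not regular. By~\eqref{eq:spread} and~\eqref{eq:eta}, this has probability at most $C\Theta re^{-c\Lambda}$.
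\end{itemize}
Sum these bounds over the $n\leq e^{3L}$ values of $t$ and combine them with Step 2. With probability at least $1-e^{-cL^3}$, we have $\tau=n$, and $S(J)$ satisfies the announced bound.\qed

\subsection{Proof of Theorem~\ref{thm:lower} and Corollary~\ref{cor:measures}}\label{sec:proof_lower}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
First assume that $q$ is large. Let $c_1$ and $c_2$ be as in Proposition~\ref{prp:priors}, and take $\eps_0\leq c_1c_2/2$. Define
\[
\bar\gamma=\min\Big(\frac q{\log^6q},\ \frac{(c_1c_2)^2}{\eps^2\log^2q}\Big)\ .
\]
If $\bar\gamma\geq2$, we take $M=\lfloor\bar\gamma q^2/N\rfloor$, so that $\bar\gamma/2\leq\gamma\leq\bar\gamma$. Otherwise, we take $M=\lceil q^2/N\rceil$, so that $1\leq\gamma\leq2$. In both cases, $\max(1,\bar\gamma/2)\leq\gamma\leq q/\log^6q$ and $\eps\Gamma\leq c_1c_2$.

Set $w=\eps\Gamma/(c_2m)$. Then $wm\leq c_1$, and thus $w\leq1/(144q^2)$. Propositions~\ref{prp:priors} and~\ref{prp:block} therefore apply.

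Suppose that a protocol solves~\eqref{eq:problem} with $n$ satisfying~\eqref{eq:n}, and set $P_l=\E[\1_{\cE}f(\rho^{(l)})]$. By Proposition~\ref{prp:priors},
\[
P_0\geq\tfrac23(1-e^{-cq})\qquad\text{and}\qquad P_M\leq\tfrac13+0.1\ .
\]
Fix $l\in[M]$. In the definitions of $P_{l-1}$ and $P_l$, replace $\1_{\cE}$ by $\1_{\cE_{[M]\setminus\{l\}}}\chi(\ba_l)\1_{|b_l|\leq2}$. This weight lies in $[0,1]$ and equals one on $\cE$. Wherever it is nonzero, $\rho^{(l-1)}$ and $\rho^{(l)}$ are states. Each of the two expectations thus changes by at most $\P(\cE^c)$.

We then condition on all the blocks except block $l$, and apply Proposition~\ref{prp:block} with $\sigma=\sigma^{(l)}$. This gives $|P_l-P_{l-1}|\leq q^{-4}+2e^{-cq}$. Since $M\leq q^3$, we obtain $|P_M-P_0|\leq2/q$, a contradiction.

It follows that $n^*(d,\eps)>q/(w^2\log^{20}(1/w))$. Since $1\leq\Gamma\leq\sqrt\gamma\log q$, we have $\log(1/w)\leq C\log(d/\eps)$ and
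\[
\frac q{w^2}\geq\frac{c_2^2q^5\gamma}{\eps^2\log^2q}\geq\frac c{\log^8q}\min\Big(\frac{q^6}{\eps^2},\frac{q^5}{\eps^4}\Big)\ .
\]
This proves the theorem when $d$ exceeds a numerical constant.

For bounded $d$, it is enough to show that $n^*(d,\eps)\geq c/\eps^2$. Embed the two-qubit states $\omega$ and $\omega'=(1-4\eps)\omega+4\eps\phi\phi^*$ in $\C^d\otimes\C^d$. The matrix $W_0$ is nonnegative on product vectors and $\tr(W_0\omega')=-2\eps$, so that $\dist(\omega',\Sep)\geq\eps$. The two states commute, and their relative entropy is at most $C\eps^2$. By Pinsker's inequality, $c/\eps^2$ copies are needed to distinguish them.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:measures}]
Both measures vanish on $\Sep$. The relative entropy of entanglement is at least $2\dist(\rho,\Sep)^2$ by Pinsker's inequality, and the entanglement of formation is at least as large~\cite{VP98}. An estimator with error $\delta$ therefore solves~\eqref{eq:problem} for $\eps=\sqrt{2\delta}$, and Theorem~\ref{thm:lower} applies.
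\end{proof}

\appendix
\section{Technical inequalities}

The first lemma is the matrix Freedman inequality of Tropp~\cite{Tro11}. It contains the scalar and matrix Bernstein inequalities.

\begin{lem}\label{lem:freedman}
Let $X_1,\ldots,X_n$ be Hermitian $k\times k$ martingale differences. Assume that, almost surely, $\|X_t\|_\infty\leq R$ and $\|\sum_t\E[X_t^2\,|\,\text{past}]\|_\infty\leq v$. Then, for all $y>0$,
\[
\P\Big(\Big\|\sum_tX_t\Big\|_\infty>\sqrt{2vy}+Ry\Big)\leq2ke^{-y}\ .
\]
\end{lem}

The next lemma is a weak form of the norm bound of Bandeira, Boedihardjo and van Handel~\cite{BBH23}, combined with Gaussian concentration.

\begin{lem}\label{lem:free}
Let $Z$ be a centered Gaussian matrix with at most $k$ rows and $k$ columns. Let $\varsigma^2=\max(\|\E ZZ^*\|_\infty,\|\E Z^*Z\|_\infty)$, and let $v^2$ be the operator norm of the covariance matrix of its entries. Then, for all $y>0$,
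\[
\P\big(\|Z\|_\infty>C\varsigma+Cv\log^{3/2}(2k)+vy\big)\leq e^{-y^2/2}\ .
\]
\end{lem}

\begin{lem}\label{lem:BL}
Let $x\in\C^q\simeq\R^{2q}$ have a density proportional to $e^{-V}$ on a symmetric convex set. Assume that $V$ is even and that $\nabla^2V\succeq qI$ on this set. Then, for any $Q\succeq0$ and $y>0$, we have $\P(x^*Qx>y\tr(Q)/q)\leq Ce^{-cy}$.
\end{lem}

\begin{proof}
The density is the product of a log-concave function and of the $\mathcal N(0,I_{2q}/q)$ density. By the theorem of Brascamp and Lieb~\cite[Theorem 5.1]{BL76}, the centered absolute moments of order at least one of any real linear form in $x$ are then at most those under $\mathcal N(0,I_{2q}/q)$. By symmetry, $x$ is centered. Hence, $\||u^*x|^2\|_{L^k}\leq Ck/q$ for any unit vector $u$ and any $k\geq1$. Diagonalizing $Q$ and using Minkowski's inequality gives $\|x^*Qx\|_{L^k}\leq Ck\tr(Q)/q$. We conclude by Markov's inequality.
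\end{proof}

Finally, we collect three standard facts. For (a) and (b), see~\cite{Jan97} and~\cite{DS01}. Part (c) follows from the inequality $e^{-z}\leq1-z+z^2/2$ for $z\geq0$.

\begin{lem}\label{lem:standard}
\begin{enumerate}
\item[(a)] A real polynomial $h$ of degree at most four in independent standard Gaussian variables satisfies $\|h\|_{L^4}\leq9\|h\|_{L^2}$.
\item[(b)] A $k\times l$ matrix with independent $\mathcal{CN}(0,1)$ entries has operator norm at most $\sqrt2(\sqrt k+\sqrt l+y)$ with probability at least $1-2e^{-y^2/2}$. A vector $x\sim\mathcal{CN}(0,I_q/q)$ satisfies $1/2\leq|x|^2\leq2$ with probability at least $1-2e^{-cq}$.
\item[(c)] Independent nonnegative random variables $Z_j$ satisfy, for all $y>0$,
\[
\P\Big(\sum_j(Z_j-\E Z_j)\leq-y\Big)\leq\exp\Big(-\frac{y^2}{2\sum_j\E Z_j^2}\Big)\ .
\]
\end{enumerate}
\end{lem}

\end{document}
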